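\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{note}{Note}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\ta}{\widetilde{\alpha}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Singularity index and Milnor number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smallest Milnor number for which Arnold's conjecture on the semicontinuity of the singularity index of oscillatory integrals fails. The conjecture holds at every real critical point of Milnor number at most $16$, and there are counterexamples of every Milnor number from $17$ onwards. It holds in generic families with at most $10$ parameters, and fails stably in families with $11$. In the positive range the singularity index is computed by the minimal exponent of the complexification. The main step is to show that the integral of $e^{iF}$ over $\bR^4$ is positive for every non-singular real cubic form $F$.
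\end{abstract}


\maketitle

\tableofcontents

\section{Introduction}\label{sectionintro}

Let $f:(\bR^n,0)\to(\bR,0)$ be a smooth germ with a critical point at the origin, and suppose that its \emph{Milnor number}
\[\mu(f):=\dim_{\bR}\bR[[x_1,\ldots,x_n]]/(\partial_1f,\ldots,\partial_nf)\]
is finite. For a smooth amplitude $\varphi$ supported near the origin we form the oscillatory integral
\[I_f(\tau,\varphi):=\int_{\bR^n}e^{i\tau f(x)}\varphi(x)\,dx.\]
If the critical point is non-degenerate, this integral has order $\tau^{-n/2}$ as $\tau\to+\infty$. The singularity index measures how much of this decay is lost in general.

\begin{defn}\label{defnindex}
The \emph{decay exponent} $\gamma(f)$ is the supremum of the numbers $\gamma$ for which the origin has a neighbourhood $U$ such that $I_f(\tau,\varphi)=O(\tau^{-\gamma})$ as $\tau\to+\infty$, for every $\varphi\in C_c^{\infty}(U)$. The \emph{singularity index} of $f$ is
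\[\beta(f):=\frac n2-\gamma(f).\]
We say that the singularity index is \emph{semicontinuous at $f$} if, for every smooth deformation $f_{\lambda}$ of $f=f_0$ and all $(x,\lambda)$ sufficiently close to $(0,0)$ with $x$ critical for $f_{\lambda}$, the germ of $f_{\lambda}-f_{\lambda}(x)$ at $x$ has singularity index at most $\beta(f)$.
\end{defn}

Arnold \cite{Arn73} conjectured that the singularity index is always semicontinuous. In the language of optics, light at a point of a caustic should be asymptotically at least as bright as at the neighbouring points. The conjecture follows from uniform estimates for simple singularities (Duistermaat \cite{Dui74}), for parabolic singularities (Colin de Verdi\`ere \cite{CdV77}) and for all phases in two variables (Karpushkin \cite{Kar86}). It is nevertheless false, as Varchenko \cite{Var76} showed with an example in three variables.

This leaves the problem of finding where the conjecture first breaks down. The closest earlier work known to us is \cite{Kar11}, where Karpushkin gives a counterexample simpler than Varchenko's, obtains a rough upper bound for the Milnor number at which the conjecture fails, and raises the prospect of lowering both the Milnor number and the codimension. In this paper we find the least possible value of each.

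\begin{thm}[Corollary \ref{corsemicont} and Theorem \ref{thmcounter} below]\label{thmmainintro}
\hfill
\begin{enumerate}[label=\roman*)]
\item If $\mu(f)\leq 16$, then the singularity index is semicontinuous at $f$.
\item For $k\geq 4$, the germ
\[f_k:=t(x_1^2+x_2^2+x_3^2)+x_1x_2x_3+t^k\]
on $\bR^4$ has Milnor number $13+k$ and singularity index $\frac12+\frac1{2k}$, whereas $f_k+\lambda t^3$ has singularity index $\frac23$ for all small $\lambda\neq0$.
\end{enumerate}
In particular, the least Milnor number at which semicontinuity fails is $17$.
\end{thm}

\begin{thm}[Theorem \ref{thmgeneric} below]\label{thmgenericintro}
In a generic family of functions with at most $10$ parameters, the singularity index is semicontinuous at every critical point. For $n\geq4$, it fails to be upper semicontinuous in every member of a non-empty open set of $11$-parameter families.
\end{thm}

We prove the positive statements by comparing $\gamma(f)$ with the \emph{minimal exponent} $\ta_f$ of the complexification of $f$. One always has $\gamma(f)\geq\ta_f$, and the minimal exponent is semicontinuous by Hodge theory. So a counterexample can only occur where the two exponents differ.

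To say when they agree, recall that by the splitting lemma we may write $f=g(x_1,\ldots,x_r)+q(x_{r+1},\ldots,x_n)$ in suitable coordinates, where $q$ is a non-degenerate quadratic form and $g$ has vanishing $2$-jet. We call $r$ the \emph{corank} of $f$, $g$ the \emph{residual germ}, and the degree three part of $g$ the \emph{cubic form} of $f$. A form is \emph{non-singular} if it has no complex critical point other than the origin.

\begin{thm}[Theorem \ref{thmequality} below]\label{thmequalityintro}
We have $\gamma(f)=\ta_f$ in each of the following cases:
\begin{enumerate}[label=\roman*)]
\item $f$ has corank at most $2$;
\item $f$ has corank $3$ and its cubic form is non-zero;
\item $f$ has corank $4$ and its cubic form is non-singular.
\end{enumerate}
\end{thm}

Part i) can also be extracted from \cite{Var76}. Parts ii) and iii) need different arguments, and neither uses the classification of singularities.

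In corank at most $3$, the decay of the integral is governed by the volumes of sublevel sets, so that there is no cancellation. What has to be shown is that the log canonical threshold can be detected on real points. We deduce this from the connectedness theorem of Koll\'ar and Shokurov.

In corank $4$ the expected exponent is $\frac43>1$, and cancellation is a real possibility. If $F$ is the cubic form, the coefficient of $\tau^{-4/3}$ is the conditionally convergent integral $c(F):=\int_{\bR^4}e^{iF}$, a transcendental function of the four moduli of the cubic surface $F=0$. It is easily seen to be non-zero for the Fermat cubic, but we need to know that it has no zeros at all.

\begin{thm}[Theorem \ref{thmpositive} below]\label{thmpositiveintro}
For every non-singular real cubic form $F$ in four variables, $c(F)>0$.
\end{thm}

Projecting from a real line on the surface, we turn $c(F)$ into a signed sum of hypergeometric integrals with exponents $(\frac13,\frac13,\frac13,\frac13,\frac13,\frac16,\frac16)$. Integrals of this type were studied by Deligne and Mostow \cite{DM86}. Their relation with lines on cubic surfaces is due to Dolgachev, van Geemen and Kond\=o \cite{DGK05}, following the uniformisation of Allcock, Carlson and Toledo \cite{ACT02}. Our argument is elementary and does not rely on these works.

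\begin{note}
The numbers $17$ and $11$ are optimal for each fixed $n\geq4$. For $n=3$ we show that semicontinuity holds up to Milnor number $27$ (Remark \ref{remthree}), but we do not determine where it first fails.
\end{note}

Section \ref{sectionprelim} collects the facts about minimal exponents that we use, together with three lemmas on oscillatory integrals. Section \ref{sectionlct} treats corank at most $3$, and Section \ref{sectioncubic} proves Theorem \ref{thmpositiveintro}. In Section \ref{sectionsemicont} we combine these results, construct the counterexamples and pass to generic families.

\section{Decay exponents and minimal exponents}\label{sectionprelim}

\noindent All critical points below have finite Milnor number, except where we discuss weighted homogeneous principal parts. By finite determinacy (\cite{AGV85}, Chapter 6), such a germ is a real polynomial in suitable coordinates, and this polynomial has an isolated complex critical point at the origin. Complex invariants of $f$ are by definition those of this polynomial. We write $A\lesssim B$ if $A\leq CB$ for a constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$.

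\subsection{Prerequisites}

Let $b_f(s)$ be the local Bernstein-Sato polynomial of $f$. The minimal exponent $\ta_f$ is the negative of the largest root of $b_f(s)/(s+1)$. By \cite{Mal75} and \cite{Var82} it is also the smallest spectral number of $f$, with the spectrum normalised to lie in $(0,n)$. Thus $-\ta_f$ is the complex oscillation index of \cite{AGV88}. We will use the following known results.

\begin{thm}\label{thmknown}
\hfill
\begin{enumerate}[label=\roman*)]
\item \emph{(\cite{Mal74}; \cite{AGV88}, Chapters 11 and 13).} $\gamma(f)\geq\ta_f$.
\item \emph{(\cite{Kol97}, Theorem 10.6).} The log canonical threshold of $f$ at the origin is $\lct(f)=\min\{\ta_f,1\}$.
\item \emph{(\cite{MP20}, Theorem E).} If $f$ has multiplicity $m$ then $\ta_f\leq n/m$, with equality if the leading form of $f$ is non-singular.
\item \emph{(\cite{Var82}).} Adding to $f$ a non-degenerate quadratic form in $k$ new variables increases $\ta_f$ by $k/2$.
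\item \emph{(\cite{Ste85}).} In a sufficiently small deformation of $f$, every critical point near the origin has minimal exponent at least $\ta_f$.
\end{enumerate}
\end{thm}

Part v) applies to smooth deformations as well, because these are induced from a polynomial versal deformation.

\begin{lem}\label{lemstable}
If $q$ is a non-degenerate real quadratic form in $k$ new variables, then $\gamma(g+q)\leq\gamma(g)+k/2$.
\end{lem}

\begin{proof}
For a product amplitude we have $I_{g+q}(\tau,\varphi\psi)=I_g(\tau,\varphi)I_q(\tau,\psi)$. If $\psi(0)\neq0$, then $|I_q(\tau,\psi)|\asymp\tau^{-k/2}$ for large $\tau$ by stationary phase.
\end{proof}

\begin{lem}\label{lemvolume}
\hfill
\begin{enumerate}[label=\roman*)]
\item If $0<c<1$ and $\gamma(f)>c$, then $|f|^{-c}$ is integrable near the origin of $\bR^n$.
\item If $\gamma(f)>1$, then $\vol\{x\in U\mid |f(x)|\leq\epsilon\}=O(\epsilon)$ for some neighbourhood $U$ of the origin.
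\end{enumerate}
\end{lem}

\begin{proof}
Take $\varphi\geq0$ of small support and equal to $1$ on a neighbourhood $U$ of the origin. Then
\[\vol\{x\in U\mid|f|\leq\epsilon\}\lesssim\int e^{-f^2/\epsilon^2}\varphi\,dx=\frac{\epsilon}{2\sqrt{\pi}}\int_{\bR}e^{-\epsilon^2\tau^2/4}I_f(\tau,\varphi)\,d\tau,\]
and $I_f(-\tau,\varphi)=\overline{I_f(\tau,\varphi)}$. In case ii) the function $I_f(\cdot,\varphi)$ is integrable, so the right hand side is $O(\epsilon)$. In case i) it is $O(\epsilon^{\gamma})$ for some $\gamma\in(c,1)$, and we sum over dyadic values of $\epsilon$.
\end{proof}

\subsection{Weighted homogeneous principal parts}

Fix weights $w_1,\ldots,w_n\in\bQ\cap(0,1)$. We write $|w|:=\sum_iw_i$ and $s^wx:=(s^{w_1}x_1,\ldots,s^{w_n}x_n)$ for $s>0$. The next lemma is a standard scaling argument. We include the proof because it matters later that the hypothesis concerns only the \emph{real} critical points of $F$.

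\begin{lem}\label{lemprincipal}
Let $F$ be a real polynomial, weighted homogeneous of degree $1$, with no critical point in $\bR^n\backslash\{0\}$. Then there is a number $c(F)\in\bC$ with the following properties.
\begin{enumerate}[label=\roman*)]
\item Let $a_{\nu}$ be Schwartz functions tending pointwise to $1$, whose derivatives of each order $\geq0$ are bounded uniformly in $\nu$. Then $\int e^{iF}a_{\nu}\,dx\to c(F)$.
\item Let $f$ be a smooth germ such that the Taylor series of $f-F$ contains only monomials of weight greater than $1$. Then, for all $\varphi$ supported in a fixed sufficiently small neighbourhood of the origin,
\[\lim_{\tau\to+\infty}\tau^{|w|}I_f(\tau,\varphi)=c(F)\varphi(0).\]
In particular $\gamma(f)\geq|w|$, with equality if $c(F)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\psi_0\in C_c^{\infty}(\bR^n)$ equal to $1$ near the origin. The function $\theta(x):=\psi_0(x)-\psi_0(2^wx)$ has compact support $K\not\ni0$. Putting $\psi_j(x):=\theta((2^{-j})^wx)$ for $j\geq1$, we have $\sum_{j\geq0}\psi_j=1$.

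Write $f^{(s)}(x):=sf((s^{-1})^wx)$. By Taylor's formula, $f^{(s)}\to f^{(\infty)}:=F$ as $s\to\infty$, locally uniformly with all derivatives. Hence there is an $s_0$ such that, for $s_0\leq s\leq\infty$, the functions $f^{(s)}$ have uniformly bounded derivatives near $K$, and gradients uniformly bounded away from zero on $K$.

Let $a$ be a function with bounded derivatives, let $j\geq1$, and put $\lambda:=2^j$. For $s_0\lambda\leq\tau\leq\infty$, we substitute $x=\lambda^wy$ and integrate by parts $N$ times to get
\begin{equation}\label{eqdyadic}
\int e^{if^{(\tau)}}a\,\psi_j\,dx=\lambda^{|w|}\int e^{i\lambda f^{(\tau/\lambda)}(y)}a(\lambda^wy)\theta(y)\,dy=O\left(\lambda^{|w|-N(1-\max_iw_i)}\right).
\end{equation}
The implied constant depends on $a$ only through its $C^N$ norm. For large $N$ the bound is summable over $j$, so we may define
\[c(F):=\sum_{j\geq0}\int e^{iF}\psi_j\,dx.\]
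Part i) follows from \eqref{eqdyadic} with $\tau=\infty$, by dominated convergence. For part ii), we have
\[\tau^{|w|}I_f(\tau,\varphi)=\sum_{j\geq0}\int e^{if^{(\tau)}(x)}\varphi((\tau^{-1})^wx)\psi_j(x)\,dx.\]
If the support of $\varphi$ is small enough, a term with $j\geq1$ vanishes unless $\tau\geq s_02^j$. So \eqref{eqdyadic} applies to all remaining terms with $j\geq1$, and we may pass to the limit term by term.
\end{proof}

\section{Small corank via log canonical thresholds}\label{sectionlct}

\noindent The threshold of integrability of a real polynomial on $\bR^n$ can exceed its log canonical threshold, because the divisors computing the latter may have no real points (see \cite{Sai07}). In this section we show that this does not happen in two variables, nor for triple points in three variables.

\subsection{Cubic polynomials in one variable}

Let $P=x^3+Ax+B\in\bC[x]$ have distinct roots, all in the unit disc. Write $r$ and $R$ for the smallest and the largest distance between two roots. The roots sum to zero, and two of the three distances are at least $R/2$. Therefore
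\begin{equation}\label{eqroots}
R\asymp|A|^{1/2}+|B|^{1/3}\quad\text{and}\quad R^4r^2\asymp|4A^3+27B^2|.
\end{equation}
Fix $c\in(0,1)$ and put
\[M(P):=\max\{1,\;R^{1-3c},\;R^{-c}r^{1-2c}\}.\]
The following is an elementary case of the estimates in terms of clusters of roots due to Phong, Stein and Sturm \cite{PSS99}.

\begin{lem}\label{lemcubic}
\hfill
\begin{enumerate}[label=\roman*)]
\item The integral of $|P|^{-2c}$ over the complex unit disc is $\lesssim M(P)^2\log(4/r)$.
\item Fix $\delta>0$. If $P$ is real and $R$ is sufficiently small, then $\int_{-\delta}^{\delta}|P|^{-c}\,dx\gtrsim M(P)$.
\end{enumerate}
\end{lem}

\begin{proof}
i) Let $x_1$ be the root nearest to $x$, and let $d:=|x-x_1|$. For another root $x_j$ we have $|x-x_j|\geq\max\{d,|x_1-x_j|/2\}$. Both of the other roots are at distance at least $r$ from $x_1$, and one of them is at distance at least $R/2$. So $|P(x)|\gtrsim d\max\{d,r\}\max\{d,R\}$, and the integral is at most a constant times
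\[\int_0^2h(\rho)^2\frac{d\rho}{\rho},\quad\text{where }h(\rho):=\rho^{1-c}\max\{\rho,r\}^{-c}\max\{\rho,R\}^{-c}.\]
On each of $(0,r]$, $[r,R]$ and $[R,2]$ the function $h$ is a constant times a power of $\rho$, and on the first interval this power is positive. Since $h(r),h(R),h(2)\lesssim M(P)$, the bound follows.

ii) Consider two roots at distance $r$. Either one of them is real or they are conjugate, so there is a real number $\xi$ within distance $r$ of both. We have $|P(x)|\lesssim r^2R$ for $|x-\xi|\leq r$, and $|P(x)|\lesssim R^3$ for $|x-\xi|\leq R$. For small $R$ both intervals lie in $[-\delta,\delta]$, on which $|P|\lesssim1$. These three bounds give the three terms of $M(P)$.
\end{proof}

\subsection{Finding a real divisor}

We use the connectedness theorem of Koll\'ar and Shokurov in the following form (\cite{KM98}, Theorem 5.48). Let $D$ be an effective $\bQ$-divisor on a smooth complex variety $X$, let $\pi:W\to X$ be a log resolution, and write $K_W+D_W=\pi^*(K_X+D)$. Then the union of the components of $D_W$ of coefficient at least $1$ is connected in a neighbourhood of each fibre of $\pi$.

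\begin{prop}\label{propreal}
Suppose that $n\leq2$, or that $n=3$ and $f$ has multiplicity $3$. If $c:=\lct(f)<1$, then $|f|^{-c}$ is not integrable on any neighbourhood of the origin in $\bR^n$.
\end{prop}

\begin{proof}
The case $n=1$ is clear. The statement is unaffected by real changes of coordinates and by multiplying $f$ by a real unit. So for $n=3$, by Weierstrass preparation, we may assume that
\[f=x^3+A(y,z)x+B(y,z),\]
where $A$ and $B$ are real and vanish at the origin. By finite determinacy we may take $A$ and $B$ to be polynomials. As $f$ is reduced, $4A^3+27B^2\neq0$. For $n=2$ we call the coordinates $y,z$.

Let $X\subseteq\bA^n_{\bC}$ be a Zariski neighbourhood of the origin on which $V:=\{f=0\}$ has no other singular point. The pair $(X,cV)$ is log canonical. It has log canonical places, that is, divisors over $X$ of log discrepancy zero, and since $c<1$ these are all centred at the origin.

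\medskip
\textbf{Claim.} There are a composition $S\to\bA^2$ of blow ups at real points lying over the origin, and an exceptional curve $E\subseteq S$, such that the centre on $S\times\bA^{n-2}$ of some log canonical place is $E\times\{0\}$.

\emph{Proof of claim.} For any such composition $S$, the union of the centres on $S\times\bA^{n-2}$ of all log canonical places has the form $Z(S)\times\{0\}$, with $Z(S)$ contained in the fibre of $S$ over the origin. The set $Z(S)$ is stable under complex conjugation. Take a log resolution $W\to X$ factoring through $S\times\bA^{n-2}$. Then $Z(S)$ is the image of the union of the components of $D_W$ of coefficient $1$, so it is closed and connected.

If $Z(S)$ is a point, then this point is real and we blow it up. Starting from $S=\bA^2$, this process must stop. Indeed, fix one log canonical place. The restriction of its valuation to $\bC(y,z)$ is non-trivial, and is therefore a multiple of a divisorial valuation. At each step we blow up the centre of this valuation, which becomes a divisor after finitely many steps (\cite{KM98}, Lemma 2.45). When the process stops, $Z(S)$ contains an exceptional curve $E$, which is the image of one of the components above. \hfill$\square$

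\medskip
Since only real points were blown up, $E$ is a real projective line. Choose a general real point $p\in E$, with real local coordinates $(t,u)$ on $S$ such that $E=\{t=0\}$. Near $p$, the Jacobian $J$ of $S\to\bA^2$ is a unit times $t^{a-1}$ for some $a\geq2$. By the claim,
\begin{equation}\label{eqnonint}
|J|^2|f|^{-2c}\text{ is not integrable near }(p,0)\text{ on the complex manifold }S\times\bA^{n-2}.
\end{equation}

If $n=2$, then near $p$ the function $f$ is a unit times $t^N$ for some $N$. By \eqref{eqnonint} we have $cN\geq a$, so $|J||f|^{-c}\asymp|t|^{a-1-cN}$ is not integrable on the real points near $p$.

Let $n=3$. Near $p$, each of $A$, $B$ and $4A^3+27B^2$ is either identically zero or a unit times a power of $t$. Regard $f$ as a polynomial $P$ in $x$ depending on $(t,u)$. By \eqref{eqroots}, both $R$ and $r$ are comparable to positive powers of $|t|$, and so $M(P)\asymp|t|^{-e}$ for some $e\geq0$. By \eqref{eqnonint} and Lemma \ref{lemcubic}.i), the function $|t|^{2(a-1-e)}\log(1/|t|)$ is not integrable near $0\in\bC$. Hence $e\geq a$. By Lemma \ref{lemcubic}.ii), the integral of $|J||f|^{-c}$ over any real neighbourhood of $(p,0)$ is then bounded below by a positive multiple of $\int_0^{t_0}t^{a-1-e}\,dt=\infty$.

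In both cases the proposition follows by the change of variables formula.
\end{proof}

\begin{cor}\label{corsmallcorank}
Let $g$ be a germ with vanishing $2$-jet, either in one or two variables, or in three variables and of multiplicity $3$. Then $\gamma(g)\leq\ta_g$.
\end{cor}

\begin{proof}
If $\lct(g)<1$, then $\gamma(g)\leq\lct(g)=\ta_g$ by Proposition \ref{propreal} and Lemma \ref{lemvolume}.i). By Theorem \ref{thmknown}.iii), this covers the case of one or two variables.

It remains to show that $\gamma(g)\leq1$ when there are three variables and $\lct(g)=1$. The cubic form $G$ of $g$ is then not the cube of a linear form. Indeed, if $G=x^3$, the weights $(\frac13,\frac14,\frac14)$ would give $\lct(g)\leq\frac56$. So the restriction of $G$ to a general real projective line is a binary cubic which is not a cube, and such a cubic has a simple real root. This gives a point $v$ of the unit sphere $S^2$ with $G(v)=0$ and $d(G|_{S^2})(v)\neq0$.

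In polar coordinates $(\rho,u)\in\bR\times S^2$, the function $g(\rho u)/\rho^3$ is smooth and equals $G(u)$ for $\rho=0$. It can therefore be taken, together with $\rho$, as part of a coordinate system near $(0,v)$. Hence, in any neighbourhood of the origin,
\[\vol\{|g|\leq\epsilon\}\gtrsim\int_{C\epsilon^{1/3}}^{\rho_0}\frac{\epsilon}{\rho^3}\,\rho^2\,d\rho\asymp\epsilon\log(1/\epsilon)\]
for suitable constants $C,\rho_0>0$. We conclude by Lemma \ref{lemvolume}.ii).
\end{proof}

\section{Corank four via lines on cubic surfaces}\label{sectioncubic}

\noindent In this section $F$ is a non-singular real cubic form in four variables, and $c(F)$ is the number given by Lemma \ref{lemprincipal} with all weights equal to $\frac13$. A real linear change of variables multiplies $c(F)$ by a positive constant. We first reduce $c(F)$ to an integral over $\bP^1(\bR)$, and then determine its sign.

\subsection{Projection from a real line}

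The surface $F=0$ contains $27$ lines, so at least one of them is real. Choose coordinates $x=(x_1,x_2)$ and $y=(y_1,y_2)$ in which this line is $y=0$. Then
\[F=x^TQ(y)x+2L(y)^Tx+C(y),\]
where $Q$ is a symmetric matrix of linear forms, $L$ is a vector of quadratic forms and $C$ is a cubic form. Put
\[D:=\det Q,\qquad\Delta:=\det\begin{pmatrix}Q&L\\L^T&C\end{pmatrix},\qquad G:=C-L^TQ^{-1}L=\frac{\Delta}{D}.\]

The quintic $\Delta$ has five distinct roots in $\bP^1(\bC)$. This is the classical fact that exactly five planes through a line on a smooth cubic surface have singular residual conic (\cite{Rei88}, Proposition 7.3). The quadratic form $D$ has two distinct roots. Indeed, smoothness of the surface along the line says that the pencil of binary quadrics $x^TQ(y)x$ has no base point, and such a pencil contains exactly two squares. It may happen that $D$ and $\Delta$ have roots in common.

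The expression
\[d\nu:=|D|^{-1/6}|\Delta|^{-1/3}\,|y_1dy_2-y_2dy_1|\]
is homogeneous of degree zero, and defines a finite measure on $\bP^1(\bR)$. We write $\sgn Q\in\{-2,0,2\}$ for the signature of $Q$.

\begin{prop}\label{propformula}
We have
\[c(F)=2\pi\,\Gamma\!\left(\tfrac43\right)\int_{\bP^1(\bR)}\cos\left(\frac{\pi}{4}\sgn Q+\frac{\pi}{6}\sgn G\right)d\nu.\]
\end{prop}

\begin{proof}
By Lemma \ref{lemprincipal}.i), $c(F)$ is the limit of $\int e^{iF-\epsilon|x|^2-\delta|y|^2}dx\,dy$ as $\epsilon,\delta\to0^+$. The integral over $x$ is Gaussian:
\[\int_{\bR^2}e^{iF-\epsilon|x|^2}dx=\pi\det(\epsilon-iQ)^{-1/2}\exp\left(iC-L^T(\epsilon-iQ)^{-1}L\right).\]
Its absolute value is at most $\pi|D|^{-1/2}$, which is locally integrable on $\bR^2$. Where $D\neq0$, it tends to $\pi|D|^{-1/2}e^{i\pi\sgn Q/4}e^{iG}$ as $\epsilon\to0$. Using dominated convergence and then polar coordinates, we obtain
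\[c(F)=\lim_{\delta\to0}\,\pi\int_{S^1}|D|^{-1/2}e^{i\pi\sgn Q/4}\left(\int_0^{\infty}e^{i\rho^3G-\delta\rho^2}d\rho\right)d\theta.\]
The integrals $\int_0^Te^{i\rho^3G}d\rho$ are $O(|G|^{-1/3})$ uniformly in $T$. So the inner integral is $O(|G|^{-1/3})$ uniformly in $\delta$, and it tends to $\Gamma(\frac43)|G|^{-1/3}e^{i\pi\sgn G/6}$. Since $|D|^{-1/2}|G|^{-1/3}=|D|^{-1/6}|\Delta|^{-1/3}$ is integrable on $S^1$, we may again pass to the limit. Finally, antipodal points of $S^1$ make complex conjugate contributions.
\end{proof}

\subsection{Positivity}

One configuration of the roots of $\Delta$ will require the following lemma. All powers in it are principal branches.

\begin{lem}\label{lemcosh}
Let $m\geq1$, and let $\mu_j>0$ and $|\vartheta_j|<\pi/2$ for $j=1,\ldots,m$. Then
\[\int_{\bR}\prod_{j=1}^m\cosh(u+i\vartheta_j)^{-\mu_j}\,du>0.\]
\end{lem}

\begin{proof}
Each factor is a Schwartz function of $u$. By Euler's beta integral and a shift of contour,
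\[\int_{\bR}\cosh(u+i\vartheta)^{-\mu}e^{-i\xi u}\,du=e^{-\vartheta\xi}\,\frac{2^{\mu-1}}{\Gamma(\mu)}\left|\Gamma\!\left(\frac{\mu+i\xi}{2}\right)\right|^2>0\]
for all $\xi\in\bR$. The integral in the statement is a positive multiple of the value at $0$ of the convolution of these Fourier transforms.
\end{proof}

\begin{thm}\label{thmpositive}
$c(F)>0$.
\end{thm}

\begin{proof}
Suppose first that the roots of $D$ are not real. Then $\sgn Q$ is constant on $\bR^2\backslash\{0\}$. As $Q(-y)=-Q(y)$, it is zero, and the integrand in Proposition \ref{propformula} is the constant $\sqrt3/2$.

From now on the roots of $D$ are real. After linear changes in $x$ and in $y$ we have $Q=\operatorname{diag}(y_1,y_2)$, so that
\[G=C-\frac{L_1^2}{y_1}-\frac{L_2^2}{y_2}.\]
The roots of $D$ cut $\bP^1(\bR)$ into two closed arcs. We call the arc $y_1y_2\geq0$ \emph{definite} and the other arc \emph{indefinite}. Points of the definite arc will be represented by unit vectors with $y_1,y_2\geq0$, so that the sign of $G$ is well defined there. Let $J_+$ and $J_-$ be the $\nu$-measures of the parts of the definite arc on which $G>0$ and $G<0$, and let $J_0>0$ be the measure of the indefinite arc. Proposition \ref{propformula} becomes
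\[c(F)=\pi\,\Gamma\!\left(\tfrac43\right)J,\qquad\text{where }J:=\sqrt3J_0+J_--J_+.\]

We next describe the signs of $G$ on the definite arc. The sign changes at each root of $\Delta$ in the interior. At an endpoint which is not a root of $\Delta$, the corresponding $L_i$ is non-zero, and so $G\to-\infty$. Thus $G$ can be positive near an endpoint only if that endpoint is a root of $\Delta$. In this situation we insert there a negative interval of length zero, and count the root as separating this interval from its positive neighbour.

With this convention, the definite arc is divided into intervals with signs
\[-,\;+,\;-,\;\ldots,\;+,\;-,\]
of which only the first and the last can have length zero. If there are $k$ positive intervals, then $2k$ distinct roots of $\Delta$ separate the intervals, so $k\leq2$. All other real roots of $\Delta$ lie on the indefinite arc, and we count them as dividing that arc, again allowing intervals of length zero at its ends. If $k=0$ then $J_+=0$ and we are done.

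Let $k\geq1$, and choose a real affine coordinate $s$ on $\bP^1$ such that $s=\infty$ is an interior point of a positive interval. After multiplying $\nu$ by a positive constant,
\[d\nu=\prod_p|s-p|^{-\mu_p}\,ds.\]
Here $p$ runs over the two roots of $D$, with $\mu_p=\frac16$, and the five roots of $\Delta$, with $\mu_p=\frac13$. A common root is listed twice. Note that $\sum_p\mu_p=2$.

\medskip
\textbf{Case 1: all roots of $\Delta$ are real.} This is automatic if $k=2$. The form $\omega:=\prod_p(s-p)^{-\mu_p}ds$ is holomorphic on the upper half plane and is $O(|s|^{-2})\,ds$ at infinity, so $\int_{\bR}\omega=0$. On the real line we have $|\omega|=d\nu$. The argument of $\omega$ is constant on each interval, and increases by $\pi\mu_p$ as $s$ passes $p$. The total increase is $2\pi$, so $\omega$ has constant phase on the interval through $\infty$ as well.

If $k=1$, the triangle inequality applied to $\int_{\bR}\omega=0$ gives $J_+\leq J_-+J_0$. Hence $J\geq(\sqrt3-1)J_0>0$.

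If $k=2$, let $m>0$ be the measure of the middle negative interval, and multiply $\omega$ by a constant of modulus one so that it is positive there. The argument of $\omega$ is then $\pm\pi/3$ on the two positive intervals, $\pm2\pi/3$ on the two outer negative intervals, and $\pm5\pi/6$ on the two pieces of the indefinite arc. The real part of $\int_{\bR}\omega=0$ reads
\[m+\frac12J_+-\frac12(J_--m)-\frac{\sqrt3}{2}J_0=0.\]
Therefore $J=3m>0$.

\medskip
\textbf{Case 2: $k=1$ and $\Delta$ has a pair of non-real roots.} By a real affine change of $s$, we may take these roots to be $\pm i$. The remaining five points are real, say $p_1\leq\cdots\leq p_5$, and their exponents in this order are
\[(\mu_1,\ldots,\mu_5)=\left(\tfrac13,\tfrac16,\tfrac13,\tfrac16,\tfrac13\right).\]
The indefinite arc is $[p_2,p_4]$, and the negative intervals are $[p_1,p_2]$ and $[p_4,p_5]$. On the upper half plane slit along $i[1,\infty)$, consider the holomorphic form
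\[\omega:=(1+s^2)^{-1/3}\prod_{j=1}^5\bigl(-i(s-p_j)\bigr)^{-\mu_j}\,ds,\]
with principal branches. Again $|\omega|=d\nu$ on the real line. On the six intervals cut out by the $p_j$, the argument of $\omega$ takes in turn the values
\[-\frac{2\pi}{3},\quad-\frac{\pi}{3},\quad-\frac{\pi}{6},\quad\frac{\pi}{6},\quad\frac{\pi}{3},\quad\frac{2\pi}{3}.\]
It follows that $J=2\re\int_{\bR}\omega$.

We now fold the contour onto the slit, so that it runs down the left bank and up the right bank. At $s=i\eta$, the factor $(1+s^2)^{-1/3}$ has argument $\pi/3$ on the left bank and $-\pi/3$ on the right bank. Since $i(e^{-i\pi/3}-e^{i\pi/3})=\sqrt3$, we get
\[\int_{\bR}\omega=\sqrt3\int_1^{\infty}(\eta^2-1)^{-1/3}\prod_{j=1}^5(\eta+ip_j)^{-\mu_j}\,d\eta.\]
Substitute $\eta=\coth u$, and write $p_j=\tan\vartheta_j$ with $|\vartheta_j|<\pi/2$. Then
\[\eta^2-1=\left|\frac{d\eta}{du}\right|=\frac{1}{\sinh^2u}\quad\text{and}\quad\eta+ip_j=\frac{\cosh(u+i\vartheta_j)}{\cos\vartheta_j\sinh u}.\]
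The powers of $\sinh u$ cancel, because $\frac23+\sum_j\mu_j=2$. The resulting integrand is conjugated by $u\mapsto-u$, and so
\[J=\sqrt3\,\prod_{j=1}^5(\cos\vartheta_j)^{\mu_j}\int_{\bR}\prod_{j=1}^5\cosh(u+i\vartheta_j)^{-\mu_j}\,du.\]
This is positive by Lemma \ref{lemcosh}.
\end{proof}

\section{Semicontinuity of the singularity index}\label{sectionsemicont}

\noindent We can now prove the remaining statements from the introduction. We use the standard fact that a germ of multiplicity $m$ in $r$ variables has Milnor number at least $(m-1)^r$, with equality if and only if its leading form is non-singular.

\subsection{Milnor number at most $16$}

\begin{thm}\label{thmequality}
Suppose that $f$ has corank at most $2$, or corank $3$ and non-zero cubic form, or corank $4$ and non-singular cubic form. Then $\gamma(f)=\ta_f$, and the singularity index is semicontinuous at $f$. In the last case $\beta(f)=\frac23$.
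\end{thm}

\begin{proof}
In corank $0$ both exponents equal $n/2$. Otherwise let $r$ be the corank and $g$ the residual germ. For $r\leq3$ we have $\gamma(g)\leq\ta_g$ by Corollary \ref{corsmallcorank}. For $r=4$ we have $\gamma(g)=\frac43$ by Lemma \ref{lemprincipal} and Theorem \ref{thmpositive}, and $\ta_g=\frac43$ by Theorem \ref{thmknown}.iii). In each case, Lemma \ref{lemstable} and parts i) and iv) of Theorem \ref{thmknown} give
\[\ta_f\leq\gamma(f)\leq\gamma(g)+\frac{n-r}{2}\leq\ta_g+\frac{n-r}{2}=\ta_f.\]
For $r=4$ this yields $\beta(f)=2-\frac43=\frac23$.

Let $f'$ be the germ at a nearby critical point of a small deformation of $f$. By parts i) and v) of Theorem \ref{thmknown}, we have $\gamma(f')\geq\ta_{f'}\geq\ta_f=\gamma(f)$. That is, $\beta(f')\leq\beta(f)$.
\end{proof}

\begin{cor}\label{corsemicont}
If $\mu(f)\leq16$, then $\gamma(f)=\ta_f$ and the singularity index is semicontinuous at $f$.
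\end{cor}

\begin{proof}
The residual germ has the same Milnor number as $f$. If it has $r\geq1$ variables and multiplicity $m\geq3$, then $(m-1)^r\leq16$. So $r\leq4$, and $m=3$ if $r\geq3$. If $r=4$ then $\mu(f)=2^4$, so the cubic form is non-singular. Theorem \ref{thmequality} applies.
\end{proof}

\begin{rem}\label{remthree}
For $n=3$ the same conclusion holds whenever $\mu(f)\leq27$. The only case not covered by Theorem \ref{thmequality} is that of multiplicity $4$ with non-singular leading form, where $\ta_f=\frac34$. There $|f|\lesssim|x|^4$, so $|f|^{-3/4}$ is not locally integrable on $\bR^3$, and $\gamma(f)\leq\frac34$ by Lemma \ref{lemvolume}.i).
\end{rem}

\subsection{Examples: cubic surfaces with a solitary node}

The counterexamples come from the mildest degeneration of a cubic surface, namely a single node, in the case that this node is an isolated point of the real locus. We use coordinates $(t,x)\in\bR\times\bR^3$. For $k\geq4$, we give $t$ the weight $\frac1k$ and each $x_i$ the weight $\frac{k-1}{2k}$. The polynomial
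\[F_k:=t|x|^2+t^k\]
is then weighted homogeneous of degree $1$, and $|w|=\frac32-\frac1{2k}$. Cubic monomials in $x$ have weight greater than $1$.

\begin{lem}\label{lemsolitary}
Let $g$ be a smooth germ such that the Taylor series of $g-F_k$ contains only monomials of weight greater than $1$. Let $q$ be a non-degenerate quadratic form in any number $l\geq0$ of new variables. Then $\beta(g+q)=\frac12+\frac1{2k}$.
\end{lem}

\begin{proof}
A real critical point of $F_k$ satisfies $tx=0$ and $|x|^2+kt^{k-1}=0$, and so is the origin. Thus Lemma \ref{lemprincipal} applies to $F_k$, and also to $F_k+q$ if the new variables are given weight $\frac12$. It gives $\gamma(g+q)\geq|w|+l/2$. By Lemma \ref{lemstable}, equality will follow once we show that $c(F_k)\neq0$.

Integrating over $x$ first, we have
\[c(F_k)=\lim_{\epsilon,\delta\to0^+}\pi^{3/2}\int_{\bR}(\epsilon-it)^{-3/2}e^{it^k-\delta t^2}\,dt.\]
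Put $\theta_+:=\frac{\pi}{2k}$ and $\theta_-:=\pi+(-1)^k\frac{\pi}{2k}$, so that $it^k=-|t|^k$ on the rays $\arg t=\theta_{\pm}$. We deform $\bR$ to the contour $\mathcal{C}$ which comes in along $\arg t=\theta_-$, passes above the origin on the unit circle, and goes out along $\arg t=\theta_+$. On $\mathcal{C}$ we may set $\epsilon=\delta=0$. Now
\[\int_{\mathcal{C}}(-it)^{a-1}e^{it^k}\,dt=\frac ik\,\Gamma\!\left(\frac ak\right)\left(e^{ia(\theta_+-\pi/2)}-e^{ia(\theta_--\pi/2)}\right).\]
For $\re a>0$ this is seen by shrinking the circular arc, and it follows for $a=-\frac12$ by analytic continuation. Since $0<\theta_--\theta_+\leq\pi$, the value at $a=-\frac12$ is non-zero.
\end{proof}

\begin{thm}\label{thmcounter}
For $k\geq4$, let $f_k:=F_k+x_1x_2x_3$. Then $\mu(f_k)=13+k$ and $\beta(f_k)=\frac12+\frac1{2k}$, while $\beta(f_k+\lambda t^3)=\frac23$ for $\lambda\neq0,-4$. In particular the singularity index is not semicontinuous at $f_k$. The same holds after adding squares of new variables.
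\end{thm}

\begin{proof}
The value of $\beta(f_k)$ is given by Lemma \ref{lemsolitary}. The partial derivatives with respect to $x$ are the quadrics
\[2tx_1+x_2x_3,\qquad2tx_2+x_1x_3,\qquad2tx_3+x_1x_2.\]
Their common zero locus in $\bC^4$ consists of eight lines: the four coordinate axes, and the four lines $x_i=2\epsilon_it$ with $\epsilon_i=\pm1$ and $\epsilon_1\epsilon_2\epsilon_3=-1$. By B\'ezout's theorem this complete intersection is reduced. So $\mu(f_k)$ is the sum of the orders of $\partial_tf_k=|x|^2+kt^{k-1}$ along the eight lines. The order is $k-1$ on the $t$-axis and $2$ on each of the other seven lines, which gives $\mu(f_k)=13+k$.

The cubic form of $f_k+\lambda t^3$ is $t|x|^2+x_1x_2x_3+\lambda t^3$. Its derivatives with respect to $x$ are the same three quadrics. Its derivative with respect to $t$ is $|x|^2+3\lambda t^2$, which vanishes on none of the eight lines if $\lambda\neq0,-4$. So this form is non-singular, and Theorem \ref{thmequality} gives $\beta(f_k+\lambda t^3)=\frac23$. Finally, $\frac12+\frac1{2k}\leq\frac58<\frac23$.
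\end{proof}

\begin{note}
The complex critical locus of $F_k$ contains the cone $t=x_1^2+x_2^2+x_3^2=0$, whose only real point is the origin. This is why the real integral decays faster than the minimal exponent predicts. For instance $\gamma(f_4)=\frac{11}{8}$, whereas $\ta_{f_4}\leq\frac43$ by Theorem \ref{thmknown}.iii).
\end{note}

\subsection{Generic families}

By an \emph{$l$-parameter family} we mean a smooth function $\Phi(x,\lambda)$ on $\bR^n\times\bR^l$. We give the space of families the Whitney $C^{\infty}$ topology. The singularity index is a function on the critical set $\{(x,\lambda)\mid d_x\Phi=0\}$.

\begin{thm}\label{thmgeneric}
\hfill
\begin{enumerate}[label=\roman*)]
\item For $l\leq10$, there is a residual set of $l$-parameter families in which every critical point satisfies the hypothesis of Theorem \ref{thmequality}. For these families the singularity index is upper semicontinuous on the critical set.
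\item For $n\geq4$ and $l\geq11$, there is a non-empty open set of $l$-parameter families for which the singularity index is not upper semicontinuous on the critical set.
\end{enumerate}
\end{thm}

\begin{proof}
i) Among jets of critical points, those of corank $r$ have codimension $r(r+1)/2$. So corank at least $5$ has codimension $15$, corank $4$ with singular cubic form has codimension $10+1=11$, and corank $3$ with zero cubic form has codimension $6+10=16$. Critical points of infinite Milnor number have infinite codimension (see \cite{AGV85}). By Thom's transversality theorem, a residual set of families with at most $10$ parameters avoids all of these.

ii) Let $\sigma$ be the $4$-jet of $f_4$ plus a sum of $n-4$ squares. In the space of $4$-jets of functions on $\bR^n$, the critical jets of corank $4$ form a manifold $M$ of codimension $n+10$ containing $\sigma$. By the computation in the proof of Theorem \ref{thmcounter}, the surface $t|x|^2+x_1x_2x_3=0$ has only one singular point, the node $x=0$. The discriminant hypersurface in the space of cubic forms is smooth at such a form. So near $\sigma$, the jets in $M$ with singular cubic form make up a smooth hypersurface $\Sigma\subseteq M$.

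Consider a germ whose jet lies in $\Sigma$ and is close to $\sigma$. Its cubic surface has a single singular point. This point is therefore real, and it is a node with definite quadratic part. In suitable real coordinates the residual germ is
\[t|x|^2+C(x)+\kappa t^4+(\text{other terms of order at least }4),\]
with $C$ a cubic form, and with $\kappa>0$ by continuity. After rescaling $t$ and $x$, we may assume that $\kappa=1$. For the weights $\frac14$ and $\frac38$, all terms other than $t|x|^2+t^4$ have weight greater than $1$. By Lemma \ref{lemsolitary} the singularity index is $\frac58$. On the other hand, germs with jet in $M\backslash\Sigma$ have singularity index $\frac23$ by Theorem \ref{thmequality}.

Suppose that the $4$-jet extension of a family meets $\Sigma$ transversally near $\sigma$. The family then has a critical point of index $\frac58$ which is a limit of critical points of index $\frac23$. This transversality condition is open, so it remains to check that it can be met. The derivative of the jet extension of $f_4$ plus squares, at the origin, is injective modulo the tangent space of $M$. Indeed, a vector tangent to $M$ must lie in the kernel of the Hessian and must annihilate the cubic form, whose four partial derivatives are linearly independent. This accounts for $n$ of the $n+11$ directions normal to $\Sigma$. We obtain the other $11$ by adding suitable polynomials, with the parameters as coefficients.
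\end{proof}

\end{document}
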